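# Sharp unique continuation for polyharmonic operators with singular lower-order terms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge2$, $0\le j<2k$ and $1<r\le\infty$. We prove that $|\Delta^ku|\le V|\nabla^ju|$ has the weak unique continuation property for every $V\in L^r_{\rm loc}$ if and only if $d/r\le 2k-j$ and $(d-2)/r\le 3k-2j$. Terms of different orders may be present simultaneously. We also answer two questions of Jeong, Kwon and Lee, by finding the optimal Sobolev class of solutions and by treating $k\ge d/2$.

## 1. Introduction

Throughout, $d\ge2$, $k\ge1$, and solutions are complex-valued. A differential inequality on a connected open set $\Omega\subset\mathbb R^d$ has the *unique continuation property* (UCP) if every solution vanishing on a nonempty open subset is zero.

### Previous results

Extending Kenig–Ruiz–Sogge [KRS], Jeong, Kwon and Lee [JKL] determined all $1<p,q<\infty$ for which
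$$\|e^{v\cdot x}u\|_q\le C\|e^{v\cdot x}\Delta^ku\|_p \tag{1.1}$$
holds uniformly in $v$. For $k<d/2$ and $V\in L^{d/2k}_{\rm loc}$, they deduced the UCP for $|\Delta^ku|\le V|u|$ in $W^{2k,p}_{\rm loc}$, provided $p>1$ and $p\ge\frac{2(d-1)}{d+2k}$. This class of potentials goes back to Jerison–Kenig [JK] and Łaba [L]. The paper [JKL] asks for the optimal range of $p$, even when $k=1$, and for a result when $k\ge d/2$.

For terms containing derivatives, the best results known to us are the following.

* For $k=1$, Wolff [W] allows a gradient coefficient in $L^d$. Koch and Tataru [KT] showed that the exponents $d/2$ and $d$ are sharp. Sharpness of $d/2k$ is announced in [JKL].
* Protter [Pr] allows bounded coefficients up to order $3k/2$; see also [G]. Coefficients with a power singularity at one point are treated in [LNW].
* Zhu [Z] obtains quantitative results with bounded coefficients of order less than $3k/2$ and a potential in $L^s$, $s>\max(2d,8k-4)/3k$.
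* Wolff [W] and Wang [Wa] study higher-order operators with simple or double characteristics. Those of $\Delta^k$ have multiplicity $k$.

### New results

Let $0\le j<2k$ and $1\le r\le\infty$. Call $(j,r)$ *admissible* if
$$\frac dr\le 2k-j\qquad\text{and}\qquad\frac{d-2}{r}\le 3k-2j. \tag{1.2}$$

**Theorem 1.** Let $(j_l,r_l)$, $l\ge1$, be finitely many admissible pairs, and let $0\le V_l\in L^{r_l}_{\rm loc}(\Omega)$. Assume either

(a) $p>1$ and all $r_l>1$, or

(b) $p=1$ and $d/r_l<2k-j_l$ for all $l$.

Then the inequality
$$|\Delta^ku|\le\sum_lV_l\,|\nabla^{j_l}u| \tag{1.3}$$
has the UCP in $W^{2k,p}_{\rm loc}(\Omega)$.

**Theorem 2.** Suppose $(j,r)$ is not admissible. Then there are a half-space $\Omega$, a function $V\in L^r_{\rm loc}(\Omega)$, and a nonzero $u\in C^\infty(\Omega)$ vanishing on a smaller half-space, such that $|\Delta^ku|\le V|\nabla^ju|$.

**Theorem 3.** If $k<d/2$, there is $V\in L^{d/2k}_{\rm loc}$ on a half-space for which $|\Delta^ku|\le V|u|$ fails to have the UCP in $W^{2k,1}_{\rm loc}$.

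Thus for $k<d/2$ the unique continuation theorem of [JKL] holds in $W^{2k,p}_{\rm loc}$ exactly when $p>1$. For $k=d/2$ it suffices that $V\in L^r_{\rm loc}$ for some $r>1$. For $k>d/2$ it suffices that $V\in L^1_{\rm loc}$.

The main novelty is the sharp treatment of derivatives. The first condition in (1.2) comes from scaling, and it implies the second when $j\le\frac{d+4}{d+2}k$. For larger $j$, scaling predicts the wrong exponent. For example:

* For $\Delta^2$ with $d\ge5$, the sharp exponents for $j=0,1,2,3$ are $d/4,\ d/3,\ d/2,\ \infty$.
* For $\Delta^3$ with $d\ge3$ and $j=4$, the sharp exponent is $\max(d/2,d-2)$.

We do not treat the borderline case $r=1$, $2k-j=d$, or strong unique continuation. In Theorem 2, the new phenomenon is the necessity of the second condition when $j\le3k/2$.

The range of (1.1) is already optimal and is empty for $k\ge d/2$. We replace it by a Carleman inequality valid for all $k$ (Section 2). We combine this with a variant of Wolff's measure lemma that also controls tails and diameters (Section 3). The counterexamples occupy Sections 5–7.

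### Notation

Write $B_s=B(0,s)$. Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$.

Let $\Gamma$ be the standard fundamental solution of $\Delta^k$, a multiple of $|x|^{2k-d}$ or $|x|^{2k-d}\log|x|$. Put $\Gamma_1=\chi(|x|)\Gamma$ and $\Gamma_s=s^{2k-d}\Gamma_1(\cdot/s)$. Then
$$\Delta^k\Gamma_s=\delta_0-\varphi_s,\qquad \varphi_s=s^{-d}\varphi(\cdot/s),\quad\varphi\in C_c^\infty(B_1). \tag{1.4}$$

## 2. A Carleman inequality adapted to a convex set

Let $\frac12\le|v|\le2$, and let $K$ be a symmetric convex set with $B_{1/N}\subset K\subset B_1$. Put $\gamma(s)=k-(d+2)/s$. For a function $a\ge0$ define
$$[a]=\inf\sum_iN^{\gamma(s_i)}|K|^{-1/s_i}\|a_i\|_{s_i}.$$
The infimum is over finite decompositions $a=\sum a_i$ and exponents $\max(1,\frac{d+2}k)\le s_i\le\infty$.

**Theorem 4.** Let $a\ge0$ and $b>0$ satisfy $[a],[b]<\infty$. For all $x_0\in\mathbb R^d$ and $u\in C_c^\infty(\mathbb R^d)$,
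$$\int a\,|e^{v\cdot x}u|^2\le C_{d,k}[a][b]\,\sup_{\eta\in K}\int b^{-1}\,|e^{v\cdot x+\eta\cdot(x-x_0)}\Delta^ku|^2 .$$

*Proof.* By translation, assume $x_0=0$. Put $P(\zeta)=\zeta\cdot\zeta$ and $\mathcal K=K+iK$, and define
$$\Pi(\xi)=\sup_{\zeta\in\mathcal K}|P(\xi+iv+\zeta)|,\qquad \|w\|_\pm=\|\Pi^{\pm k/2}\widehat w\|_2 .$$

*Step 1: division.* We use the classical device of Malgrange and Hörmander (cf. [H, §7.3]). If $q$ is a polynomial of degree at most $2k$ and $\Phi$ is entire, then
$$|\Phi(0)|\sup_{\mathcal K}|q|\lesssim|\mathcal K|^{-1}\int_{\mathcal K}|q\Phi|. \tag{2.1}$$
By John's theorem and equivalence of norms on polynomials, it suffices to prove this with $\mathcal K$ replaced by the complex unit ball. If it failed, there would be $q_n\to q\ne0$ and $\Phi_n(0)=1$ with $q_n\Phi_n\to0$ in $L^1$, hence locally uniformly. Choose a small circle about $0$, in a complex line, on which $q$ has no zero. The maximum principle gives $\Phi_n(0)\to0$, a contradiction.

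The same equivalence of norms gives $\Pi(\xi+\eta)\approx\Pi(\xi)$ for $\eta\in K$. Apply (2.1) to $\Phi=\widehat u(\xi+iv+\cdot)$ and $q=P(\xi+iv+\cdot)^k$. Multiply by $\Pi(\xi)^{-k/2}$ and use Minkowski's inequality. This yields
$$\|e^{v\cdot x}u\|_+\lesssim\sup_{\eta\in K}\|e^{(v+\eta)\cdot x}\Delta^ku\|_- . \tag{2.2}$$

*Step 2: the symbol.* We claim that
$$\Pi\gtrsim N^{-1},\qquad\int\Pi^{-d-2}\,d\xi\lesssim|K|^{-1}. \tag{2.3}$$
Let $h(\xi)=\sup_{\eta\in K}\xi\cdot\eta$. Since $P(\zeta+\eta)-P(\zeta-\eta)=4\zeta\cdot\eta$, we have
$$\Pi(\xi)\gtrsim|P(\xi+iv)|+h(\xi)+h(v).$$
This gives the first claim.

The function $P(\xi+iv)$ vanishes on $\Sigma=\{\theta\perp v:|\theta|=|v|\}$. Outside the $\frac14$-neighbourhood of $\Sigma$ its modulus is $\gtrsim1+|\xi|^2$, so that region contributes $O(1)$ to the integral.

Inside the neighbourhood, write $\xi=\theta+\sigma$, with $\theta\in\Sigma$ and $\sigma$ in the two-dimensional normal plane. Then $\Pi(\xi)\gtrsim|\sigma|+h(\theta)+h(v)$. Let $K^\circ=\{h\le1\}$ be the polar body. Integration in $\sigma$ bounds the contribution by a constant times
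$$\int_\Sigma(h(\theta)+h(v))^{-d}d\theta\le\frac1{h(v)}\int_\Sigma h(\theta)^{1-d}d\theta\approx\frac{|K^\circ\cap v^\perp|_{d-1}}{h(v)}\lesssim|K^\circ|\lesssim|K|^{-1}.$$
Here we used that $K^\circ$ contains the cone with base $K^\circ\cap v^\perp$ and apex $v/h(v)$.

*Step 3.* For $s\ge\max(1,\frac{d+2}k)$, (2.3) gives $\|\Pi^{-k}\|_s\lesssim N^{\gamma(s)}|K|^{-1/s}$. By the Hölder and Hausdorff–Young inequalities,
$$\int|a_i||w|^2\le\|a_i\|_{s_i}\|w\|_{2s_i'}^2\lesssim\|a_i\|_{s_i}\|\Pi^{-k}\|_{s_i}\|w\|_+^2 .$$
Hence $\int a|w|^2\lesssim[a]\|w\|_+^2$. The dual of this inequality for $b$ is $\|g\|_-^2\lesssim[b]\int b^{-1}|g|^2$. Combining both with (2.2) proves the theorem. ∎

## 3. Choosing the weight

The idea of choosing $v$ according to the concentration of an exponentially tilted measure is due to Wolff [W]. The sets $K_v$ below are analogues of the Macbeath regions of convex geometry (cf. [BL]).

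Let $\mathcal C$ be an open ball and $H$ a smooth convex function on $\mathbb R^d$. For $v,v'\in\mathcal C$ put
$$D(v,v')=H(v)+H(v')-2H\big(\tfrac{v+v'}2\big),$$
$$K_v=\{\xi:\ v\pm\xi\in\mathcal C,\ D(v+\xi,v-\xi)\le1\}.$$
The function $\xi\mapsto D(v+\xi,v-\xi)$ is even and convex, and vanishes at $0$. So $K_v$ is a symmetric convex neighbourhood of $0$. For $T\ge1$, the corresponding set for $H/T$ lies between $K_v$ and $TK_v$.

**Lemma 5.** Let $0<\tau<1$. For all $v\in\mathcal C$ outside a set of measure at most $C_d\tau|\mathcal C|$,
$$v'\in\mathcal C,\ D(v,v')\le1\quad\Longrightarrow\quad v'-v\in64\tau^{-1}K_v .$$

*Proof.* We first show that
$$v\in m+sK_m,\ 0\le s\le1\quad\Longrightarrow\quad\tfrac{1-s}2K_m\subset K_v\subset3K_m . \tag{3.1}$$
Subtract from $H$ its tangent plane at $m$. Then $H\ge0$, and $H\le1$ on $m+K_m$. The first inclusion follows from $v\pm(1-s)K_m\subset m+K_m$.

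For the second, let $\xi\in K_v$ and $v^*=2m-v$. The points $m\pm\xi/2$ are the midpoints of $v^*$ and $v\pm\xi$. So they lie in $\mathcal C$, and
$$H(m+\xi/2)+H(m-\xi/2)\le H(v^*)+H(v)+\tfrac12\le\tfrac32 .$$
Thus $\xi/3\in K_m$, which proves (3.1).

Let $K'_m$ be the sets associated with $H/2$, and put
$$Y_m=m+\big(K_m'\setminus(1-\tau)K'_m\big),\qquad n(v)=\int_{\mathcal C}\frac{1_{Y_m}(v)}{|K'_m|}\,dm .$$
Then $\int n\le d\tau|\mathcal C|$. It therefore suffices to prove the implication when $n(v)<24^{-d}$.

Suppose $D(v,v')\le1$. Put $m_0=(v+v')/2$, so that $v\in m_0+K_{m_0}$, and consider
$$M=\tfrac12(v+m_0)+\tfrac14K_{m_0}\subset m_0+\tfrac34K_{m_0}.$$
For $m\in M$, both $v$ and $2m-v$ lie in $m_0+K_{m_0}$. Hence $D(v,2m-v)\le2$, that is, $v\in m+K'_m$. Also $\frac18K_{m_0}\subset K'_m\subset6K_{m_0}$ by (3.1).

If $v\in Y_m$ for every $m\in M$, then $n(v)\ge4^{-d}6^{-d}$, which is excluded. So $v\in m+(1-\tau)K'_m$ for some $m\in M$. By (3.1) for $H/2$,
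$$K_v\supset\tfrac12K'_v\supset\tfrac\tau4K'_m\supset\tfrac\tau{32}K_{m_0}.$$
Since $v'-v\in2K_{m_0}$, the lemma follows. ∎

**Lemma 6.** Let $\mathbf e$ be a unit vector and $N\ge20$. Let $\mu,\nu$ be finite positive measures, with $\mu\ne0$ supported in $B_{2N^2}$. There are $v\in B(\mathbf e,\frac1{10})$, a point $x_0$, a symmetric convex set $K$ with $B_{c/N}\subset K\subset B_1$, and a continuous function $0<\omega\le1$, such that
$$\int\omega\,d\nu\lesssim|K|\,\|\nu\|, \tag{3.2}$$
$$\sup_{\eta\in K}\int\omega^{-1}e^{2v\cdot x+2\eta\cdot(x-x_0)}d\mu\lesssim\int e^{2v\cdot x}d\mu . \tag{3.3}$$
All constants depend only on $d$.

*Proof.* Take $\mathcal C=B(\mathbf e,\frac1{10})$, $\mathcal C'=B(\mathbf e,\frac1{20})$ and $H(v)=\log\int e^{2v\cdot x}d\mu$. Define
$$p_v(x)=e^{2v\cdot x-H(v)},\qquad d\mu_v=p_v\,d\mu,\qquad\pi_v(x)=\frac{p_v(x)^{1/4}}{\int_{\mathcal C}p_{v'}(x)^{1/4}dv'} .$$
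With suitable constants, each of the following three properties fails on at most a quarter of $\mathcal C'$.

(i) $\int\pi_v\,d\nu\lesssim\|\nu\|$. This follows from $\int_{\mathcal C}\pi_v(x)\,dv=1$ and Markov's inequality.

(ii) $K_v\supset B_{2c/N}$. Since $|\nabla H|\le4N^2$, the nonnegative function $H(v+e_i/N)+H(v-e_i/N)-2H(v)$ has integral $N^{-2}\int\partial_i^2H\le8$ on every line parallel to $e_i$. By Markov's inequality, these $d$ functions are all $O(1)$ on three quarters of $\mathcal C'$. Convexity then gives the inclusion.

(iii) $\int_{\mathcal C}e^{-D(v,v')/4}dv'\lesssim|K_v|$. Apply Lemma 5 to $H/T$ with $\tau=\tau_0/T$, for $T=1,2,4,\dots$ and a small $\tau_0=\tau_0(d)$. Outside the union of the exceptional sets, $\{v':D(v,v')\le T\}\subset v+CT^2K_v$ for all these $T$. Now sum over $T$.

Fix $v$ with all three properties, and put
$$K=\tfrac12K_v,\qquad x_0=\tfrac12\nabla H(v),\qquad\omega=\min(1,|K_v|\pi_v).$$
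Then (i) gives (3.2). Since $\int(p_vp_{v'})^{1/2}d\mu=e^{-D(v,v')/2}$, Minkowski's inequality and (iii) give
$$\|\pi_v^{-1}\|_{L^2(\mu_v)}\le\int_{\mathcal C}e^{-D(v,v')/4}dv'\lesssim|K_v| .$$
Thus $\|\omega^{-1}\|_{L^2(\mu_v)}\lesssim1$. For $\eta\in K$,
$$\log\int e^{4\eta\cdot(x-x_0)}d\mu_v=H(v+2\eta)-H(v)-2\eta\cdot\nabla H(v)\le1 .$$
The Cauchy–Schwarz inequality now gives (3.3). ∎

## 4. Proof of Theorem 1

In case (a), decrease $p$ so that $1<p<\min r_l$. Suppose that a nonzero solution vanishes on an open set. Let $0<\varepsilon<1$ be small, depending only on $d,k,p$ and the pairs.

**Step 1: normalization.** There is an open ball disjoint from $\operatorname{supp}u$ whose boundary meets $\operatorname{supp}u$ at a point $x_*\in\Omega$. Replace it by a ball of small radius $\rho$ internally tangent at $x_*$, and rescale that ball to $B_1$. The norms on $B_5$ of the new coefficients are at most
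$$\rho^{2k-j_l-d/r_l}\|V_l\|_{L^{r_l}(B(x_*,6\rho))}.$$
These tend to $0$ with $\rho$, because the exponent is nonnegative and can vanish only when $r_l<\infty$.

Apply the Kelvin transform $u^*(x)=|x|^{2k-d}u(x/|x|^2)$, which satisfies $\Delta^ku^*(x)=|x|^{-2k-d}(\Delta^ku)(x/|x|^2)$ (see [GGS, Ch. 6]). It introduces terms with pairs $(i,r_l)$, $i\le j_l$. These still satisfy the hypotheses, and we add them to the list. Finally, cut off near the origin.

We obtain $U\in W^{2k,p}(\mathbb R^d)$ with the following properties:

* $\operatorname{supp}U\subset\overline{B_1}$, and the support contains a unit vector $\mathbf e$;
* $U$ satisfies (1.3) for $|x|>\frac12$, with $\|V_l\|_{L^{r_l}(\mathbb R^d)}\le\varepsilon$.

Polyharmonic functions are analytic, so $\Delta^kU\not\equiv0$ on $B(\mathbf e,\frac1{20})$.

**Step 2: rescaling.** For large $\lambda=N^2$, put $u=U(\cdot/\lambda)$ and $f=\Delta^ku$. The coefficients become $V_l^\lambda=\lambda^{j_l-2k}V_l(\cdot/\lambda)$. Let $s_l=\max(r_l,\frac{d+2}k)$. The two conditions (1.2) say precisely that
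$$2(j_l-2k+d/r_l)\le-\gamma(s_l).$$
Define
$$W_l(x)=\|V_l^\lambda\|_{L^{r_l}(B(x,1))},\qquad W_0=\varepsilon N^{-k},\quad s_0=\infty,\qquad W=\sum_{l\ge0}W_l .$$
For $l\ge1$ we have $\|W_l\|_s\lesssim\|V^\lambda_l\|_{r_l}$ whenever $s\ge r_l$. Hence
$$\|W_l\|_{s_l}\lesssim\varepsilon N^{-\gamma(s_l)}\quad(l\ge0),\qquad\|W\|_\infty\lesssim\varepsilon. \tag{4.1}$$

**Step 3: a local estimate.** Put $F(x)=\|f\|_{L^p(B(x,1))}$ and $u_0=\varphi*u\in C_c^\infty$. By (1.4),
$$u=\Gamma_1*f+u_0,\qquad|\Delta^ku_0|\lesssim F.$$
Let $1/q_l=1/p-1/r_l$. Convolution with $\nabla^{j_l}\Gamma_1$ maps $L^p$ to $L^{q_l}$. This is Young's inequality if $d/r_l<2k-j_l$. In the case of equality it is the Hardy–Littlewood–Sobolev inequality, since then $1<p<q_l<\infty$. Therefore
$$\|\nabla^{j_l}u\|_{L^{q_l}(B(x,1))}\lesssim\|f\|_{L^p(B(x,2))}+\|u\|_{L^1(B(x,2))}\lesssim\|f\|_{L^p(B(x,3))}+\|u_0\|_{L^1(B(x,2))}.$$
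Covering by balls of radius $\frac12$ shows that $\|f\|^2_{L^p(B(x,3))}\lesssim\int_{B(x,4)}F^2$. So (1.3) and Hölder's inequality give
$$F^2\lesssim W^2\cdot\big(1_{B_4}*(F^2+|u_0|^2)\big)\qquad\text{for }|x|>\lambda/2+1. \tag{4.2}$$

**Step 4: the contradiction.** Apply Lemma 6 to
$$d\mu=\frac{F^2}W\,dx,\qquad d\nu=\sum_{s_l<\infty}\big(\varepsilon^{-1}N^{\gamma(s_l)}W_l\big)^{s_l}dx .$$
By (4.1), $\|\nu\|\lesssim1$. Put $Z=\int e^{2v\cdot x}d\mu$, $b=\omega W$ and $a=1_{B_4}*b$. Since $\omega\le1$, (3.2) and (4.1) give
$$\|\omega W_l\|_{s_l}\lesssim\varepsilon N^{-\gamma(s_l)}|K|^{1/s_l}.$$
Thus $[a],[b]\lesssim\varepsilon$, where Section 2 is used with $N/c$ in place of $N$.

The region $|x|\le\lambda/2+1$ contributes at most $C_{U,\varepsilon}\lambda^Ce^{1.1\lambda}$ to $Z$. The ball $B(\lambda\mathbf e,\lambda/20+1)$ contributes at least $c_U\lambda^{-C}e^{1.6\lambda}$. So the first contribution is $o(Z)$ as $\lambda\to\infty$.

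By Cauchy–Schwarz and (3.3) with $\eta=0$, we have $Z\lesssim\int\omega e^{2v\cdot x}d\mu$. Inserting (4.2) gives
$$Z\lesssim o(Z)+\int a\,e^{2v\cdot x}F^2+\int a\,|e^{v\cdot x}u_0|^2 .$$
The first integral is at most $\|a\|_\infty\|W\|_\infty Z\lesssim\varepsilon^2Z$. By Theorem 4 and (3.3), the second is
$$\lesssim\varepsilon^2\sup_{\eta\in K}\int e^{2v\cdot x+2\eta\cdot(x-x_0)}\frac{F^2}{\omega W}\,dx\lesssim\varepsilon^2Z .$$
Hence $0<Z\le(C\varepsilon^2+o(1))Z$, with $C$ independent of $U$, $\varepsilon$ and $\lambda$. This is impossible for small $\varepsilon$. ∎

## 5. Moving the sources of an approximate solution

All our counterexamples use one correction lemma. Notation from Sections 2–4 is no longer in force.

Let $t=x_d$ and $S=\{0<t<t_0\}$, where $t_0$ is a small power of $2$. Fix an integer $a\ge1$ and put $\kappa(x)=t^{-a-1}$. Call a positive function $m$ on $S$ *moderate* if $m\lesssim e^{-c/t}$, and $m(x)\approx m(x')$ whenever $|x-x'|\le1/\kappa(x)$.

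Given a small power $\theta$ of $2$, tile each layer $\{2^{-n-1}\le t<2^{-n}\}\subset S$ by cubes $Q$ of side $\ell_Q=\theta2^{-n(a+1)}\approx\theta/\kappa$.

**Lemma 7.** Let $m$ be moderate and $C_1\ge1$. There are $R\ge1$ and $\theta$, which remain valid when $t_0$ is decreased, with the following property.

Let $U\in C^\infty(S)$ satisfy $|\Delta^kU|\le m$. For each $Q$, let $\sigma_Q$ be supported in the concentric cube $\frac12Q$, with $\int\sigma_Q=1$ and $\|\sigma_Q\|_1\le C_1$. Then there is $h$ with $|h-\Delta^kU|\le m/2$ such that, with
$$c_Q=\int_Qh,\qquad w=\sum_Q\Gamma_{R\ell_Q}*(c_Q\sigma_Q-h1_Q),\qquad u=U+w,$$
we have $\Delta^ku=\sum_Qc_Q\sigma_Q$ in $S$.

*Proof.* By (1.4), we must solve $h-Th=\Delta^kU$, where
$$Th=1_S\sum_Q\varphi_{R\ell_Q}*\Big(h1_Q-\sigma_Q\int_Qh\Big).$$
Suppose $|h|\le m$ and $R\theta$ is small. At a point $x$, only $O(R^d)$ terms are nonzero, and $m\approx m(x)$ on the corresponding cubes. Each bracket has mean zero, so each term is
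$$\lesssim(R\ell_Q)^{-d-1}\ell_Q\,m(x)|Q|=R^{-d-1}m(x).$$
Thus $T$ has operator norm $O(1/R)$ for the norm $\|h/m\|_\infty$. Choose $R$, and then $\theta$, so that this is at most $\frac13$. The Neumann series gives $h$. ∎

From now on constants may depend on $R$ and $\theta$. In each application $|U|\lesssim e^{-c/t}$, so the $L^1$ norm of $u$ on a $c\ell_Q$-neighbourhood of $Q$ is $O(e^{-c/t})$.

Suppose that the derivatives of $\sigma_Q$ of each order are bounded by a power of $1/t$. Interior elliptic estimates then show that all derivatives of $u$ tend to zero faster than any power of $t$. So $u$, extended by zero, is smooth on $\Omega=\{t<t_0/2\}$.

## 6. Point sources

Here we concentrate the sources on tiny balls, an idea from [KN] and [KT].

Assume $2k-j<d$. Take $a=1$, $U=e^{-1/t}$ and $m=\Delta^kU\approx t^{-4k}e^{-1/t}$. In Lemma 7 we then have $|c_Q|\approx m|Q|$ on $Q$.

Suppose that $\Psi_Q\in W^{2k,1}_{\rm loc}$ satisfy, uniformly in $Q$,
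$$\Psi_Q=\Gamma\text{ outside }B_1,\qquad\|\Delta^k\Psi_Q\|_1\le C_1,\qquad|\nabla^j\Psi_Q|\ge c\text{ on }B_1. \tag{6.1}$$
Let $x_Q$ be the centre of $Q$, and let $\rho_Q=\ell_Q^M$ with $M\ge2$. Put
$$X=(x-x_Q)/\rho_Q,\qquad\sigma_Q(x)=\rho_Q^{-d}(\Delta^k\Psi_Q)(X).$$
Since $\Psi_Q-\Gamma$ has compact support, $\int\sigma_Q=1$ and $\Gamma*\Delta^k\Psi_Q=\Psi_Q$. Let $u$ be given by Lemma 7.

The function $\nabla^j\Gamma$ is homogeneous of degree $2k-d-j<0$, so $\nabla^j\Gamma_s=\nabla^j\Gamma$ on $B_{s/2}$. On $B(x_Q,\rho_Q)$ we therefore have
$$\nabla^ju=c_Q\Big(\rho_Q^{2k-d-j}(\nabla^j\Psi_Q)(X)+O(\ell_Q^{2k-d-j})\Big).$$
The error collects $\nabla^jU$, the terms containing $h$, and the other sources, which are at distance $\gtrsim\ell_Q$. For small $t_0$ the first term dominates. Hence $u\not\equiv0$ in $\Omega$, and $|\Delta^ku|\le V|\nabla^ju|$ with
$$V=C\sum_Q\rho_Q^{j-2k}\,1_{|X|<1}\frac{|\Delta^k\Psi_Q|}{|\nabla^j\Psi_Q|}(X). \tag{6.2}$$
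For any given $\delta>0$, the sum $\sum\rho_Q^\delta$ over the cubes meeting a bounded set converges if $M$ is large.

**Proof of Theorem 2 when $d/r>2k-j$.** It suffices to find one smooth $\Psi$ satisfying (6.1). Indeed, each cube then contributes $O(\rho_Q^{d-(2k-j)r})$ to $\int V^r$.

If $j=0$, smooth out $\Gamma$ near the origin while keeping its strict sign.

If $j\ge1$, take a smooth $\Psi_0$ equal to $\Gamma$ for $|x|\ge\frac12$. Put $\Psi=\Psi_0+\chi(|x|)q(x)$, where $q$ is a small complex homogeneous polynomial of degree $j$. The function $|\nabla^j\Gamma|$ is a nonzero multiple of $|x|^{2k-d-j}$, so $\nabla^j\Psi\neq0$ for $\frac12\le|x|\le1$. Complex symmetric $j$-tensors form a space of real dimension at least $2d$, in which the image of $\nabla^j\Psi_0$ has measure zero. So for almost every $q$, $\nabla^j\Psi\ne0$ on $B_{1/2}$ as well. ∎

**Proof of Theorem 3.** Let $j=0$. Choose a smooth $\psi>0$ with $\psi(s)=1$ for $s\le0$ and $\psi(s)=s^{-2}$ for $s\ge2$. Put
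$$L=1/\rho_Q,\qquad s=\log(1/|x|),\qquad\Psi_Q(x)=\Gamma(x)\psi(s/L).$$
For $0<|x|<1$ and $i\le2k$, uniformly in $L\ge1$,
$$|\Psi_Q|\ge c,\qquad|\nabla^i\Psi_Q|\lesssim|x|^{2k-d-i}\psi(s/L),\qquad|\Delta^k\Psi_Q|\lesssim\frac{|x|^{-d}\psi(s/L)}{L+s}.$$
A point is removable for $W^{1,1}$ when $d\ge2$. So $\Psi_Q\in W^{2k,1}(B_1)$ with norm $O(L)$, and (6.1) holds. By (6.2),
$$\int_QV^{d/2k}\lesssim\int_0^\infty(L+s)^{-d/2k}ds\approx\rho_Q^{d/2k-1}.$$
Thus $V\in L^{d/2k}_{\rm loc}(\Omega)$ for large $M$.

On a $c\ell_Q$-neighbourhood of $Q$, the function $u-c_Q\rho_Q^{2k-d}\Psi_Q(X)$ is polyharmonic. Interior estimates give $\|u\|_{W^{2k,1}(Q)}\lesssim t^{-C}e^{-c/t}$. Hence the extension of $u$ by zero belongs to $W^{2k,1}_{\rm loc}(\Omega)$. ∎

## 7. Necessity of the second condition

It remains to prove Theorem 2 when $d/r\le2k-j$ and $(d-2)/r>3k-2j$. These inequalities force $j\ge1$. Fix $0<\varepsilon<\frac18$ and an integer $a\ge3$ such that
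$$\beta:=j-\frac{3k}2+\frac{d-2}r\Big(\frac12-2\varepsilon\Big)>0,\qquad a\min(\beta,1)>2k. \tag{7.1}$$
Write $x=(y,z,t)\in\mathbb R\times\mathbb R^{d-2}\times\mathbb R$.

Near a sparse family of planes $z=z_0$, we switch between harmonic exponentials, as in the classical constructions of Pliś [Pl] and Meshkov [M]. The space between the planes is filled by almost harmonic radial waves. If $d=2$, put $\rho=\varrho=0$ below and omit the radial waves.

### 7.1. One block

Let $\phi(t)=t^{-a}(1+(\log_2t)^2)$. Since $a\ge3$, direct differentiation gives $\phi'<0<\phi''$. We work on $\frac14\le t\le4$. For large $\lambda$ put
$$b=\lambda^{-3/4},\qquad b_1=\lambda^\varepsilon b,\qquad s=\lambda^{-1/4-\varepsilon},\qquad s_1=2ds .$$
Then $b_1\ll s$, $\lambda sb_1=1$, $\lambda s^4\le1$ and $\lambda s^2\ge\lambda^{1/4}$.

Let $\varrho=\operatorname{dist}(z,s\mathbb Z^{d-2})\le s_1/4$. For a given lattice point $z_0$, write $\rho=|z-z_0|$. Define
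$$E(\rho,t)=\exp\big(-\lambda\phi(t)+\tfrac\lambda2\phi''(t)(s_1-\rho)^2\big).$$
We have $E(\rho,t)\approx E(0,t)$ for $\rho\le b_1$, and
$$E(\rho,t)\le e^{-c\lambda s(\rho-\varrho)}E(\varrho,t)\qquad(\varrho\le\rho\le s_1). \tag{7.2}$$
Put $\alpha=(d-3)/2$, $L=\alpha+2k/\varepsilon$ and $\langle\xi\rangle=(1+\xi^2)^{1/2}$.

*Beam waves.* Let $\psi=\phi-\frac12s_1^2\phi''$, so that $E(0,t)=e^{-\lambda\psi(t)}$. Let $t_l=l\lambda^{-1/2}$. For each $z_0$ and each positive integer $l$, take
$$g=\chi(\rho/b_1)\langle\rho/b\rangle^{-L}\chi(\lambda^{1/2}t-l)\exp\Big(-\lambda\psi(t_l)-\lambda\psi'(t_l)\big(t-t_l+i(-1)^ly\big)\Big).$$
The exponential is harmonic, and its modulus is $\approx E(0,t)$ on the support of $g$. Put $\mathbf n_g=(-1)^le_y$.

*Radial waves.* Let $G=e^{-\lambda\phi}$, continued holomorphically, and let $\tau=t+i(\rho-s_1)$. Taylor's formula and $\lambda s^4\le1$ give $|G(\tau)|\approx E(\rho,t)$ for $\rho\le s_1$. With $M=8k$, take for each $z_0$
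$$g=\lambda^{-2k-M}\chi(\rho/s_1)\big(1-\chi(\rho/b)\big)(\rho/b)^{-\alpha}\sum_{n=0}^Mc_n\rho^{-n}G^{(M-n)}(\tau),$$
where $c_0=1$ and $2i(n+1)c_{n+1}=(n+\alpha)(n+1-\alpha)c_n$. Put $\mathbf n_g=(z-z_0)/\rho$.

Since $\lambda\rho\gtrsim\lambda^{1/4}$ on the support, the term $n=0$ dominates. Where the cutoff factors equal $1$, we thus have $|g|\approx\lambda^{-2k}(\rho/b)^{-\alpha}E(\rho,t)$.

Let $U_\lambda$ be the sum of all the waves. Only boundedly many are nonzero near any point. Define
$$A_\lambda=\big(\langle\varrho/b\rangle^{-L}+\lambda^{-2k}\langle\varrho/b\rangle^{-\alpha}\big)E(\varrho,t),\qquad\delta_\lambda=1+\lambda^{3k/2}e^{-\lambda(\varrho-b_1)_+}.$$
The logarithms of both functions are $O(\lambda)$-Lipschitz.

**Lemma 8.**

(i) Every wave satisfies $|g|\lesssim A_\lambda$. At each point, some wave satisfies $|g|\gtrsim A_\lambda$.

(ii) Put $\zeta_g=-\phi'(t)(e_t+i\mathbf n_g)$. For every multi-index $\gamma$,
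$$\lambda^{-|\gamma|}\partial^\gamma g=\zeta_g^\gamma\, g+O(\lambda^{-1/4}A_\lambda).$$

(iii) $|\Delta^kU_\lambda|\lesssim\delta_\lambda A_\lambda$.

*Proof.* (i) The upper bound follows from (7.2). For the lower bound, take $z_0$ nearest to $z$, and $l$ nearest to $\lambda^{1/2}t$. If $\varrho\le b$, use the beam wave. If $b\le\varrho\le b_1/2$, use the larger of the beam wave and the radial wave. If $\varrho\ge b_1/2$, use the radial wave: by the choice of $L$, the first term of $A_\lambda$ is then at most a constant times the second.

(ii) A derivative falling on a cutoff, an amplitude factor or $\mathbf n_g$ costs $O(\lambda^{3/4})$. Moreover, $\phi'(\tau)$ and $\psi'(t_l)$ both equal $\phi'(t)+O(\lambda^{-1/4})$ on the relevant supports.

(iii) For a beam wave, $\Delta^kg$ is the exponential times
$$(\Delta_z+\partial_t^2-2\lambda\psi'(t_l)\partial_t)^k$$
applied to the amplitude. Each factor costs $O(\lambda^{3/2})$. So $|\Delta^kg|\lesssim\lambda^{3k/2}A_\lambda1_{\varrho\le b_1}$.

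For radial waves, note that every holomorphic $\Phi$ satisfies
$$\Delta\big(\rho^{-\alpha-n}\Phi(\tau)\big)=-2in\rho^{-\alpha-n-1}\Phi'(\tau)+(n+\alpha)(n+1-\alpha)\rho^{-\alpha-n-2}\Phi(\tau).$$
On $b\le\rho\le s_1/2$ the sum therefore telescopes, and $\Delta g$ is a constant multiple of $\lambda^{-2k-M}(\rho/b)^{-\alpha}\rho^{-M-2}G(\tau)$. Hence in this region
$$|\Delta^kg|\lesssim\lambda^{2k}(\lambda b)^{-M-2}A_\lambda\le A_\lambda.$$
On $\rho\le b$, the prefactor $\lambda^{-2k}$ gives $|\Delta^kg|\lesssim E(0,t)\lesssim A_\lambda$. On $\rho\ge s_1/2$, (7.2) gives $|\Delta^kg|\lesssim\lambda^{2k}e^{-c\lambda s^2}A_\lambda\lesssim A_\lambda$. ∎

### 7.2. Joining the blocks

Let $\lambda_n=2^{an}$ and $\varsigma_n=n+\log_2t$. On $S$, summing over those $n$ with $|\varsigma_n|\le2$, define
$$U(x)=\sum_n\chi(\varsigma_n/2)U_{\lambda_n}(2^nx),\qquad A(x)=\sum_nA_{\lambda_n}(2^nx),$$
$$m(x)=Ct^{-2k}\sum_n(\delta_{\lambda_n}A_{\lambda_n})(2^nx).$$
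Uniformly as $t\to0$,
$$\log A_{\lambda_n}(2^nx)=-t^{-a}\big(1+\varsigma_n^2+o(1)\big). \tag{7.3}$$
Some $n$ always has $|\varsigma_n|\le\frac12$. So the terms with $|\varsigma_n|\ge1$, and with them all errors caused by the new cutoffs, are exponentially small relative to $A$. It follows that $A$ and $m$ are moderate. For large $C$, Lemma 8 gives
$$|\Delta^kU|\le m,\qquad|\nabla^iU|\lesssim_i\kappa^iA,\qquad m\lesssim t^{ak/2}\kappa^{2k}A. \tag{7.4}$$
Fix $R$ and $\theta$ from Lemma 7 for this $m$ and $C_1=1$.

**Lemma 9.** For small $t_0$ and some $c>0$, each cube $\frac12Q$ contains a ball $B_Q$ of radius $c\ell_Q$ on which $|\nabla^jU|\ge c\kappa^jA$.

*Proof.* By (7.4) with $i=j+1$, it suffices to find one point of $\frac14Q$ with such a lower bound. If this is impossible, there are cubes $Q_\nu$, whose centres $x_\nu$ have heights tending to $0$, such that
$$\sup_{\frac14Q_\nu}\frac{|\nabla^jU|}{\kappa^jA}\to0.$$
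Consider the functions $X\mapsto U(x_\nu+X/\kappa(x_\nu))/A(x_\nu)$.

On bounded sets of $X$, each direction $\mathbf n_g$ varies by $O((\lambda b)^{-1})=o(1)$. By Lemma 8(ii), after passing to a subsequence, each of the boundedly many rescaled waves converges in $C^\infty_{\rm loc}$ to a function $c_ge^{\zeta\cdot X}$. By Lemma 8(i) and (7.3), some $c_g$ is nonzero. Call such waves *surviving*. Their exponents are
$$\zeta=\Big(a(1+\varsigma^2)-\frac{2\varsigma}{\log2}\Big)(e_t+i\mathbf n)\ne0,$$
where $\varsigma$ and $\mathbf n$ are the limits of $\varsigma_n$ and $\mathbf n_g$. We check that these exponents are distinct.

* If surviving waves come from different blocks, (7.3) forces the values $\varsigma=\frac12$ and $\varsigma=-\frac12$. Their $t$-components then differ.
* Within one block, at most two beam waves survive. They have consecutive indices $l$, hence opposite directions $\pm e_y$. All radial directions are orthogonal to $e_y$.
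* A surviving radial wave has $\rho-\varrho=O(1/(\lambda s))=o(s)$ in the coordinates of its block, by (7.2). For two such waves in one block,
$$s\le|z_0-z_0'|\le\varrho\,|\mathbf n_g-\mathbf n_{g'}|+o(s).$$
Since $\varrho\lesssim s$, their limiting directions differ.

The limit of the rescaled functions is thus a nontrivial combination of exponentials with distinct nonzero exponents, so it is not a polynomial. But it is analytic and its $j$-th derivatives vanish on an open set. This is a contradiction. ∎

### 7.3. End of the proof of Theorem 2

Apply Lemma 7 with $\sigma_Q$ a standard nonnegative bump function of integral $1$ on $B_Q$. The resulting $u=U+w$, extended by zero, is smooth on $\Omega$. It satisfies
$$|\Delta^ku|\lesssim m\sum_Q1_{B_Q}.$$
Since $\|\nabla^j\Gamma_\ell\|_1=C\ell^{2k-j}$, (7.4) gives
$$|\nabla^jw|\lesssim\kappa^{j-2k}m\lesssim t^{ak/2}\kappa^jA .$$
For small $t_0$, Lemma 9 therefore gives $|\nabla^ju|\gtrsim\kappa^jA$ on every $B_Q$. In particular $u\not\equiv0$, and $|\Delta^ku|\le V|\nabla^ju|$ with
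$$V=\frac{Cm}{\kappa^jA}\lesssim\sum_{|\varsigma_n|\le2}2^{2kn}\lambda_n^{-j}\,\delta_{\lambda_n}(2^nx)$$
for $t>0$, and $V=0$ for $t\le0$.

We have $\delta_\lambda\lesssim1+\lambda^{3k/2}1_{\varrho\le2b_1}$. The periodic set $\{\varrho\le2b_1\}$ has density
$$\approx(b_1/s)^{d-2}=\lambda^{-(d-2)(1/2-2\varepsilon)}.$$
So on every bounded set, by (7.1),
$$\|V\|_{L^r}\lesssim\sum_{n\ge0}2^{2kn}\big(\lambda_n^{-j}+\lambda_n^{-\beta}\big)<\infty .$$
This completes the proof of Theorem 2. ∎
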